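\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}
\usepackage{fullpage}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{problem}[lemma]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathcal F}
\newcommand{\D}{\mathcal D}
\newcommand{\g}{\mathfrak g}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Spin}{\mathit{Spin}}
\DeclareMathOperator{\tr}{Trace}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\la}{\lambda}
\newcommand{\pd}{\partial}
\newcommand{\co}{\colon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

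\title{Banach's isometric subspace problem for moments of cross-sections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a symmetric convex body in $\R^N$ is an ellipsoid as soon as its $n$-dimensional central cross-sections, for some $2\le n<N$, have linearly equivalent tensors of fourth moments. The only possible exceptions are hyperplane sections in dimensions $N=4,8,16,28,32$, and there we prove the same for moments of degree $2N$. Thus Banach's isometric conjecture remains true, in every dimension, when the cross-sections are compared through finitely many numbers only. The degree four cannot be lowered.
\end{abstract}

\maketitle

\section{Introduction}

The starting point of this paper is a question of Banach \cite{Banach}. He asked whether a normed space must be Euclidean if its subspaces of a fixed dimension are mutually isometric. In terms of the unit ball it reads as follows.

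\begin{problem}\label{p:banach}
Let $V$ be a finite-dimensional real vector space, $2\le n<\dim V$, and let $B\subset V$ be a convex body with $B=-B$. Suppose that the cross-sections $B\cap X$, $X\in\Gr_n(V)$, are linear images of one another. Must $B$ be an ellipsoid?
\end{problem}

The answer is now known to be positive. The case $n=2$ is due to Auerbach, Mazur and Ulam \cite{AMU}, and the cases of even $n$ and of $\dim V\ge n+2$ to Gromov \cite{Gromov}. Bor, Hern\'andez-Lamoneda, Jim\'enez-Desantiago and Montejano \cite{BHJM} treated $n\equiv1\pmod 4$, $n\ne133$. Ivanov, Mamaev and Nordskova \cite{IMN} settled the case $n=3$, and later obtained a local version for $n\le3$ \cite{IMN2}. Finally, Lu and Yang \cite{LY} solved the problem for all odd~$n$.

These results require linear maps that carry one cross-section exactly onto another. We show that it is enough for the maps to match a single tensor. For an even $d$, define the \emph{moment form of degree $d$} of a body $K$ in a vector space $X$ by
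$$
 P_K(\xi)=\int_K \xi(x)^d\,dx,\qquad \xi\in X^*.
$$
This is a homogeneous polynomial on $X^*$. Two forms are \emph{linearly equivalent} if they differ by an invertible linear substitution. The equivalence class of $P_K$ does not depend on the normalization of~$dx$.

\begin{problem}\label{p:moments}
Does the answer to Problem \ref{p:banach} remain positive if one only assumes that the cross-sections have linearly equivalent moment forms of one fixed degree~$d$?
\end{problem}

For $d=2$ this assumption is void, since all positive definite quadratic forms are equivalent. So $d=4$ is the best one can hope for. Equivalence of moment forms says little about an individual body. A regular hexagon and a disc have proportional moment forms of degree~4, and for every $d$ an infinite-dimensional family of convex bodies has the moment form of the ball.

Convexity plays no role in our arguments. By a \emph{body} we mean a set $\{\Psi\le1\}$, where the function $\Psi$ is Lipschitz, positively 1-homogeneous, and positive away from~0. Every convex body with 0 in its interior is of this kind. Symmetric bodies and ellipsoids are always centered at~0.

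\begin{theorem}\label{t:main}
Let $2\le n<N$ and let $d\ge4$ be even. If $n=N-1$ and $N\in\{4,8,16,28,32\}$, assume in addition that $d\ge 2N$. Let $B\subset\R^N$ be a symmetric body whose cross-sections by $n$-dimensional linear subspaces have linearly equivalent moment forms of degree~$d$. Then $B$ is an ellipsoid.
\end{theorem}

In $\R^4$, the setting of \cite{IMN}, it thus suffices to compare the eighth moments, and $d=64$ works for all $n$ and $N$. The symmetry assumption can be dropped if volumes are matched as well.

\begin{cor}\label{c:nonsym}
Let $n$, $N$, $d$ be as in Theorem \ref{t:main} and let $B\subset\R^N$ be any body. Suppose that for all $X,X'\in\Gr_n(\R^N)$ there is a linear bijection $L\co X\to X'$ such that $L(B\cap X)$ and $B\cap X'$ have the same volume and the same moment form of degree~$d$. Then $B$ is an ellipsoid centered at~$0$.
\end{cor}

Theorem \ref{t:main} settles Problem \ref{p:moments} for all but finitely many triples $(n,N,d)$. The remaining ones, with $4\le d<2N$ in the five listed dimensions, are left open. In particular, we do not know the answer for hyperplane sections in $\R^4$ with $d=4$ or~$6$.

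Moments of cross-sections have been used to characterize balls before. Myroshnychenko, Ryabogin and Saroglou \cite{MRS} proved that a function on the sphere with isotropic restrictions to all equators is constant. There a Euclidean structure is given in advance, while here finding it is the main difficulty. Moment tensors also appear in \cite{LY}, as a tool for choosing exact equivalences in a Lipschitz way.

\subsection*{Local and global assumptions}
In contrast with \cite{IMN2}, an open set of cross-sections is not enough in Theorem~\ref{t:main}. Let $N=n+1$. Since $d-1$ is odd, the transform
$$
 f\mapsto F(u)=\int_{S^n}f(x)|\ip ux|^{d-1}dx
$$
is a bijection of the space of smooth even functions on $S^n$, as is well known. The $d$-th derivative of $F$ at $u\in S^n$ in a direction $\xi$ is a constant multiple of $\int_{S^n\cap u^\perp}f(x)\ip\xi x^d\,dx$. Choose $F\ne0$ supported near a pair of antipodal points. For small $\varepsilon$, the body with radial function $(1+\varepsilon f)^{1/(n+d)}$ is convex and is not an ellipsoid. Yet its cross-sections have the same moment form as those of the ball, outside an arbitrarily small set of hyperplanes.

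\subsection*{Outline of the proof and organization of the paper}
The proof rests on a notion of tangency that sees only the moments of degree $d$ (Definition \ref{d:weak}). Tilting a cross-section produces quadratic vector fields that are tangent to it in this weak sense. They are the analogues of the quadratic fields of Ivanov, Mamaev and Nordskova \cite[\S5]{IMN}. If they have a common quadratic first integral, then $B$ is an ellipsoid (Proposition \ref{prop:quadric}).

We find such an integral in two ways. For $d\ge 2N$, a positivity argument turns weak tangency into exact polynomial identities. We combine them with a construction of Lu and Yang \cite{LY}: the trivialization of the bundle of equivalences over a map of nonzero degree, the polynomials \eqref{e:Fm}, and the idea of comparing two consecutive ones are theirs. In \cite{LY} these polynomials are multiples of powers of the norm, which is not available here.

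For small $d$ we use reductions of structure groups, following Gromov \cite{Gromov}, and rely on the results of \cite{BHJM} and of \v Cadek and Crabb \cite{CC}. They give the moment form a large rotation group. If this group is not the whole orthogonal group, we construct a foliation of $S^n$ by spheres of dimension greater than $n/2$ and less than $n$, which is impossible.

Section \ref{sec:plan} states the three main propositions and derives the theorem and the corollary. Section~\ref{sec:frames} constructs the vector fields and proves Proposition \ref{prop:quadric}. Large degrees are treated in Section \ref{sec:large}, and arbitrary degrees in Sections \ref{sec:groups} and~\ref{sec:round}.

\section{Preliminaries and the main propositions}\label{sec:plan}

\subsection{Notation and the model cross-section}
A \emph{form} is a homogeneous polynomial. Since $d$-th powers of linear functions span the forms of degree $d$, the moment form $P_K$ determines the integrals of all such forms over $K$. The moment form of an ellipsoid is a power of a quadratic form, and it determines the ellipsoid. If $\rho=1/\Psi$ is the radial function of $B$, $X\in\Gr_n(\R^N)$, and $h$ is a form of degree $e$, then
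\begin{equation}\label{e:polar}
 \int_{B\cap X}h=\frac1{n+e}\int_{S^{N-1}\cap X}h\,\rho^{n+e}.
\end{equation}
We use Funk's theorem (see \cite[Appendix C]{Gardner}): a continuous even function on $S^n$ with equal integrals over all equators is constant.

\emph{Everywhere below except in \S\ref{subsec:main}, we assume that $N=n+1\ge3$, that $d\ge4$ is even, and that $B=\{\Psi\le1\}\subset\R^{n+1}$ is a symmetric body whose hyperplane sections have linearly equivalent moment forms of degree $d$.}

Fix a body $K\subset\R^n$ that is a linear copy of one of the cross-sections, and let $P=P_K$. We identify vectors with covectors by the standard inner product. The group $GL(n)$ acts on positive forms of degree $d$ by
$$
 (g\cdot P)(\xi)=|\det g|\,P(g^T\xi),
$$
so that $g\cdot P_K=P_{gK}$. The operator $|\det g|^{1/d}g^T$ maps the set $\{g\cdot P\le1\}$ onto $\{P\le1\}$, hence the action is proper. Therefore the orbit of $P$ is an embedded submanifold and the stabilizer $G$ of $P$ is compact. Replacing $K$ by a linear image, we assume that $G\subset O(n)$. We denote by $G^0$ the identity component of $G$ and by $\g$ its Lie algebra. The infinitesimal action of $L\in\Hom(\R^n,\R^n)$ is
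\begin{equation}\label{e:LP}
 (L\cdot P)(\xi)=\int_K\dv\big(\ip\xi y^dLy\big)\,dy=dP_\xi(\widehat L\xi),
 \qquad \widehat L=L^T+\tfrac1d(\tr L)\,\mathrm{id}.
\end{equation}
The map $L\mapsto\widehat L$ is a linear bijection, equal to $-\mathrm{id}$ on $\g$. Hence an operator $S$ satisfies $dP_\xi(S\xi)\equiv0$ if and only if $S\in\g$.

\begin{defn}\label{d:weak}
A homogeneous polynomial vector field $W$ on $\R^n$ of degree $e\le d+1$ is \emph{weakly tangent} if
$$
 \int_K\dv(hW)=0\qquad\text{for every form $h$ of degree } d+1-e .
$$
A form $q$ is a \emph{common integral} if $dq(W)\equiv0$ for every weakly tangent quadratic field~$W$.
\end{defn}

Weak tangency depends on $K$ only through $P$. It is preserved by linear combinations, and by multiplication by forms as long as the degree does not exceed $d+1$. By \eqref{e:LP}, the elements of $\g$ are weakly tangent linear fields.

\subsection{Steps of the proof}

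\begin{prop}\label{prop:quadric}
If some nonzero quadratic form is a common integral, then $B$ is an ellipsoid.
\end{prop}

\begin{prop}\label{prop:large}
If $n$ is odd and $d\ge2n+2$, then some nonzero quadratic form is a common integral.
\end{prop}

\begin{prop}\label{prop:round}
If $n$ is odd and $n\notin\{3,7,15,27,31\}$, then $G=O(n)$.
\end{prop}

The last statement is linked to the first one by the following lemma.

\begin{lemma}\label{l:round}
If $G=O(n)$, then $|y|^2$ is a common integral.
\end{lemma}

\begin{proof}
In this case $P$ is proportional to the moment form of the unit ball. By the divergence theorem, a weakly tangent quadratic field $W$ satisfies $\int_{S^{n-1}}h\ip{W}{y}=0$ for all forms $h$ of degree $d-1$. Taking $h=|y|^{d-4}\ip Wy$ gives $\ip Wy\equiv0$.
\end{proof}

\subsection{Deduction of Theorem \ref{t:main} and Corollary \ref{c:nonsym}}\label{subsec:main}
We need Gromov's theorem on fields of convex bodies (see also the introduction of \cite{IMN}).

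\begin{theorem}[\cite{Gromov}]\label{t:gromov}
Let $2\le n<N$, where $n$ is even or $N\ge n+2$. If symmetric convex bodies $K_X\subset X$ depend continuously on $X\in\Gr_n(\R^N)$ and are linear images of one another, then they are ellipsoids.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{t:main}]
If $n$ is odd and $N=n+1$, the theorem follows from the three propositions and Lemma \ref{l:round}.

Otherwise let $K_X\subset X$ be the convex body with support function $P_{B\cap X}^{1/d}$. Up to scale, this is the $L_d$-centroid body of the cross-section. By Theorem \ref{t:gromov} it is an ellipsoid, so each $P_{B\cap X}$ is a power of a quadratic form. Thus for the intersection of $B$ with any $(n+1)$-dimensional subspace we have $G=O(n)$. This intersection is an ellipsoid by Lemma \ref{l:round} and Proposition \ref{prop:quadric}. Hence $\Psi^2$ satisfies the parallelogram law and $B$ is an ellipsoid.
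\end{proof}

\begin{proof}[Proof of Corollary \ref{c:nonsym}]
Let $B'$ be the symmetric body whose radial function $\rho'$ satisfies
$$
 2\rho'(x)^{n+d}=\rho(x)^{n+d}+\rho(-x)^{n+d}.
$$
By \eqref{e:polar}, the cross-sections of $B$ and $B'$ have the same moment forms. So $B'$ is an ellipsoid, and we may assume that it is the unit ball. For $L$ as in the statement, the ellipsoids $L(B'\cap X)$ and $B'\cap X'$ have the same moment form. They therefore coincide, and $L$ is an isometry. Thus all cross-sections of $B$ have the same volume.

By \eqref{e:polar} and Funk's theorem, $\rho(x)^n+\rho(-x)^n$ is constant on the sphere. So is $\rho(x)^{n+d}+\rho(-x)^{n+d}$. Since $t\mapsto t^{(n+d)/n}$ is strictly convex, these two constants determine $|\rho(x)^n-\rho(-x)^n|$. An odd continuous function on the sphere has a zero, hence this difference vanishes and $B=B'$.
\end{proof}

\section{Frames and weakly tangent vector fields}\label{sec:frames}

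A \emph{frame} at $u\in S^n$ is a linear bijection $A\co\R^n\to u^\perp$ such that $A^{-1}(B)$ has moment form $P$. Frames exist at every $u$ by our assumption on $B$, because scalar matrices act on forms by arbitrary positive factors. The frames at $u$ form one orbit of the right action of~$G$.

\begin{lemma}\label{l:local}
Let $\Sigma\subset GL(n)$ be a small smooth submanifold through $\mathrm{id}$ whose tangent space there is complementary to $\g$. Let $A_0(u)\co\R^n\to u^\perp$ be a smooth family of bijections, defined near $u_0\in S^n$, such that $A_0(u_0)$ is a frame. Then near $u_0$ there is a Lipschitz map $u\mapsto g(u)\in\Sigma$ with $g(u_0)=\mathrm{id}$ such that every $A_0(u)g(u)$ is a frame.
\end{lemma}

\begin{proof}
The moment form $P_u$ of $A_0(u)^{-1}(B)$ lies in the orbit of $P$, and it is Lipschitz in $u$ by \eqref{e:polar}. The map $g\mapsto g\cdot P$ is a diffeomorphism of $\Sigma$ onto a neighborhood of $P$ in the orbit. Define $g(u)$ by $g(u)\cdot P=P_u$.
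\end{proof}

Thus the frames form a principal $G$-bundle over $S^n$ with Lipschitz local sections. Let $\F$ be a connected component of its total space. As $S^n$ is simply connected, $\F$ is a principal $G^0$-bundle. It is a reduction of the structure group of $TS^n$ to $G^0$.

Let $\Omega\subset S^n$ be open and let $u\co\Omega\to S^n$ be a Lipschitz map under which null sets have null preimages. Let $A(p)$ be a frame at $u(p)$ that is Lipschitz in $p\in\Omega$. At a point of differentiability, for a tangent vector $a$, we define an operator $R_a$ and a covector $\la_a$ on $\R^n$ by
\begin{equation}\label{e:R}
 (\pd_aA)y=AR_ay+\la_a(y)\,u .
\end{equation}
For two tangent vectors $a,b$ we put
\begin{equation}\label{e:W}
 W_{ab}(y)=\la_b(y)R_ay-\la_a(y)R_by .
\end{equation}
If $A$ is a local section, that is, $u(p)=p$, then differentiating $\ip u{Ay}=0$ gives
\begin{equation}\label{e:lambda}
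 \la_a(y)=-\ip a{Ay},
\end{equation}
so in this case $a\mapsto\la_a$ is a linear bijection.

\begin{lemma}\label{l:tangent}
For almost every $p\in\Omega$, all the fields $W_{ab}$ are weakly tangent.
\end{lemma}

\begin{proof}
Let $\psi=e^{-\Psi}$. By the theorems of Rademacher and Fubini, for almost every $p$ the map $A$ is differentiable at $p$ and $\psi$ is differentiable at almost every point of the hyperplane $u(p)^\perp$. Fix such a~$p$. For any frame $A$ and any form $f$ of degree $d$, integration in polar coordinates gives
\begin{equation}\label{e:exp}
 \int_{\R^n}f(y)\psi(Ay)\,dy=(n+d)!\int_Kf .
\end{equation}
Differentiate this in the direction $a$, using dominated convergence:
$$
 \int_{\R^n}f(y)\Big(d(\psi\circ A)_y(R_ay)+\la_a(y)\,d\psi_{Ay}(u)\Big)\,dy=0 .
$$
Take $f=h\la_b$ with $\deg h=d-1$, and subtract the same identity with $a$ and $b$ exchanged. The terms containing $d\psi(u)$ cancel. Integrating by parts and using \eqref{e:exp} again, we get
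$$
 0=\int_{\R^n}d(\psi\circ A)(hW_{ab})=-(n+d)!\int_K\dv(hW_{ab}) .
$$
This is the required identity.
\end{proof}

\subsection*{Proof of Proposition \ref{prop:quadric}}
Let $q\ne0$ be a quadratic common integral. For $L\in\g$ the field $y_1Ly$ is weakly tangent, hence $dq(Ly)=0$. So $q$ is $G^0$-invariant, and for $u\in S^n$ and $x\perp u$ the number
$$
 f(u,x)=q(A^{-1}x),\qquad A\in\F_u,
$$
is well defined. The function $f$ is locally Lipschitz by Lemma \ref{l:local}.

We claim that $f$ does not depend on $u$. Take a local section $A$ of $\F$ and a point $u$ where the conclusion of Lemma \ref{l:tangent} holds. Let $0\ne x\perp u$, let $y=A^{-1}x$, and let $a\in T_uS^n$ be orthogonal to $x$. Then $\la_a(y)=0$ by \eqref{e:lambda}. Differentiating $Ay=x$ along $a$, with $x$ fixed, gives $\pd_ay=-R_ay$. For $b$ with $\la_b(y)=1$ this vector equals $-W_{ab}(y)$, hence $\pd_af=0$. By Fubini's theorem, for almost every $x$ the Lipschitz function $f(\cdot,x)$ has zero derivative almost everywhere on the connected sphere $S^n\cap x^\perp$. It is therefore constant, and by continuity this holds for all~$x$.

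We obtain a function $Q$ on $\R^{n+1}$ with $Q\circ A=q$ for all $A\in\F$. It is quadratic on every 2-plane, so it is a quadratic form by the parallelogram law. Its restrictions to all hyperplanes have the same nonzero rank. If $Q$ had a nontrivial kernel, the rank would be smaller on hyperplanes containing the kernel than on the others. If $Q$ were nondegenerate and indefinite, the rank would drop on hyperplanes tangent to its null cone. Hence $Q$ is definite, and we may assume it positive.

Use $Q$ as the Euclidean structure on $\R^{n+1}$. The frames from $\F$ are now isometries defined on $(\R^n,q)$, so $\int_{B\cap X}Q^{d/2}$ is the same for all hyperplanes $X$. By \eqref{e:polar} and Funk's theorem the radial function of $B$ is constant.
\qed

\section{Proof of Proposition \ref{prop:large}}\label{sec:large}

In this section $n$ is odd and $d\ge2n+2$.

\subsection{From weak tangency to exact identities}
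Given operators $R_1,\dots,R_n$ and covectors $\la_1,\dots,\la_n$ on $\R^n$, define $W_{ab}$ by \eqref{e:W} and put
\begin{equation}\label{e:omega}
 \omega_y(v)=\det\begin{pmatrix} v&R_1y&\cdots&R_ny\\ 0&\la_1(y)&\cdots&\la_n(y)\end{pmatrix}.
\end{equation}
This is a 1-form on $\R^n$ whose coefficients are forms of degree $n$. For all $y,v,v'\in\R^n$ we have
\begin{equation}\label{e:laplace}
 \omega_y(v)\,v'-\omega_y(v')\,v=\sum_{a<b}\pm\det\big(v,v',(R_cy)_{c\ne a,b}\big)\,W_{ab}(y),
\end{equation}
with signs depending only on $n$, $a$ and $b$. Indeed, for any covector $\ell$ the square matrix
$$
 \begin{pmatrix} v&v'&R_1y&\cdots&R_ny\\ 0&0&\la_1(y)&\cdots&\la_n(y)\\ \ell(v)&\ell(v')&\ell(R_1y)&\cdots&\ell(R_ny)\end{pmatrix}
$$
is singular, because its last row is a combination of the first $n$ rows. The Laplace expansion along the last two rows is \eqref{e:laplace} evaluated on~$\ell$.

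The bound on $d$ is used only in the next lemma.

\begin{lemma}\label{l:exact}
Suppose that all $W_{ab}$ are weakly tangent. Then $\omega_y(W(y))\equiv0$ for every weakly tangent quadratic field $W$.
\end{lemma}

\begin{proof}
Let $\Delta(y)=\omega_y(W(y))$, a form of degree $n+2$. Put $v=W(y)$ in \eqref{e:laplace} and let $v'=e_l$ be a basis vector. This expresses the field $\Delta e_l$ as a combination of $W$ and the $W_{ab}$ with polynomial coefficients. So $\Delta e_l$ is weakly tangent:
\begin{equation}\label{e:Delta}
 \int_K\pd_l(h\Delta)=0\qquad\text{for all $l$ and all forms $h$ of degree } d-n-1 .
\end{equation}
Take $h=y_lh'$ and sum over $l$. Euler's identity gives $(n+d)\int_Kh'\Delta=0$ for all forms $h'$ of degree $d-n-2$. Hence the term $\Delta\,\pd_lh$ contributes nothing to \eqref{e:Delta}, and $\int_Kh\,\pd_l\Delta=0$. Since $d-2n-2$ is even and nonnegative, we may choose $h=|y|^{d-2n-2}\pd_l\Delta$. Then
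$$
 \int_K|y|^{d-2n-2}(\pd_l\Delta)^2\,dy=0 .
$$
Thus $\pd_l\Delta=0$ for all $l$, and $\Delta=0$.
\end{proof}

\subsection{A global family of frames}
The following construction is taken from \cite{LY}, where it is applied to exact equivalences.

\begin{lemma}\label{l:global}
There exist a Lipschitz map $u\co S^n\to S^n$ of degree $D>0$, under which null sets have null preimages, and a Lipschitz family $A(p)\in\F_{u(p)}$, $p\in S^n$.
\end{lemma}

\begin{proof}
The bundle $\F$ is classified by an element of $\pi_{n-1}(G^0)$. Even homotopy groups of compact Lie groups are finite \cite{Serre}, so this element has a finite order $D$. View $S^n$ as a subset of $\C\times\R^{n-1}$ and let $u(re^{i\theta},v)=(re^{iD\theta},v)$. The pullback $u^*\F$ is trivial and has a continuous section.

Approximate this section uniformly by a smooth map $\widetilde A\co S^n\to\Hom(\R^n,\R^{n+1})$, and let $A(p)$ be the point of $\F_{u(p)}$ nearest to $\widetilde A(p)$. Locally $\F_{u(p)}=A'(p)G^0$ with $A'$ Lipschitz. When $\widetilde A$ is close to the compact submanifold $A'G^0$, the nearest point depends smoothly on the pair $(A',\widetilde A)$. Hence $A$ is Lipschitz.
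\end{proof}

\subsection{Construction of the integral}
Let $A$ be given by Lemma \ref{l:global}. For integers $m\ge1$ define
\begin{equation}\label{e:Fm}
 F_m(y)=\int_{S^n}|Ay|^{2m}\det\big(Ay,(\pd_1A)y,\dots,(\pd_nA)y\big)\,dp,
\end{equation}
where the derivatives are taken along a positively oriented orthonormal basis of $T_pS^n$. This is a form of degree $N+2m$ in $y$.

\smallskip
\textit{Step 1}: Every $F_m$ is a common integral.
The number $F_m(y)$ is the integral of the pullback of the $n$-form $\beta=|x|^{2m}\iota_x\vol$ under the map $p\mapsto A(p)y$. Since $d\beta=(N+2m)|x|^{2m}\vol$, Cartan's formula and Stokes' theorem give
$$
 (dF_m)_y(v)=(N+2m)\int_{S^n}|Ay|^{2m}\det\big(Av,(\pd_1A)y,\dots,(\pd_nA)y\big)\,dp .
$$
This holds for every smooth family of linear maps $A(p)$, and by mollification for every Lipschitz one. By \eqref{e:R}, the last determinant equals $\det(A,u)\,\omega_y(v)$, where $\omega$ is the 1-form \eqref{e:omega} associated with the point $p$. If $v=W(y)$ for a weakly tangent quadratic field $W$, it vanishes for almost every $p$ by Lemmas \ref{l:tangent} and~\ref{l:exact}.

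\smallskip
\textit{Step 2}: There is an $m$ such that $F_m\ne0$ and $F_{m+1}\ne0$.
Fix $y\ne0$. The unit vector $A(p)y/|A(p)y|$ is orthogonal to $u(p)$, so as a map $S^n\to S^n$ it is homotopic to $u$. Hence
\begin{equation}\label{e:degree}
 \int_{S^n}|Ay|^{-N}\det\big(Ay,(\pd_1A)y,\dots,(\pd_nA)y\big)\,dp=D\,\vol(S^n)\ne0 .
\end{equation}
If the claim fails, the set $J=\{m:F_m=0\}$ contains one of any two consecutive positive integers, and $\sum_{m\in J}1/m=\infty$. By M\"untz's theorem, on any compact subinterval of $(0,\infty)$ the function $t^{-N}$ is a uniform limit of linear combinations of $t^{2m}$, $m\in J$. This contradicts \eqref{e:degree}.

\smallskip
\textit{Step 3}: For this $m$, the ratio $q=F_{m+1}/F_m$ is a quadratic form.
Since $F_m\ne0$, there is a point $p$ at which all $W_{ab}$ are weakly tangent and $\omega\not\equiv0$. Whenever $\omega_y\ne0$, the span of the vectors $W_{ab}(y)$ contains the hyperplane $\ker\omega_y$, by \eqref{e:laplace}. By Step 1, both $dF_m$ and $dF_{m+1}$ vanish on this hyperplane. Therefore $dF_m\wedge dF_{m+1}\equiv0$.

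Put $e=N+2m$. Contraction with the radial field gives $eF_m\,dF_{m+1}=(e+2)F_{m+1}\,dF_m$. Thus $F_{m+1}^e=cF_m^{e+2}$ for a constant $c\ne0$, that is, $q^e=cF_m^2$. By unique factorization, a rational function with a polynomial power is a polynomial. So $q$ is a nonzero quadratic form. It is a common integral by Step~1, and Proposition \ref{prop:large} is proved.
\qed

\section{Symmetries forced by topology}\label{sec:groups}

For a subspace $Z\subset\R^n$, let $O(Z)$ be the group of orthogonal maps that fix $Z^\perp$ pointwise. The goal of this section is the following statement.

\begin{prop}\label{prop:Z}
If $n$ is odd and $n\notin\{3,7,15,27,31\}$, then $G\supset O(Z)$ for some $Z$ with $\dim Z>n/2$.
\end{prop}

It suffices to find a subgroup of $G$ that fixes $Z^\perp$ pointwise and is transitive on the unit sphere of $Z$, since then $P$ is $O(Z)$-invariant.

Let $\tau\in\pi_{n-1}(SO(n))$ be the class of $TS^n$. We call a homomorphism $\sigma\co H\to SO(n)$ of a compact connected Lie group a \emph{reduction} if $\tau\in\sigma_*\pi_{n-1}(H)$. The bundle $\F$ shows that the inclusion of $G^0$ is a reduction. For an integer $M=2^{4a+b}c$ with $c$ odd and $0\le b\le3$, let $r(M)=8a+2^b$ be the Radon--Hurwitz number, and put $r=r(n+1)$. We use three known results.
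\begin{enumerate}
\item[(A)] (Adams \cite{Adams}.) The standard inclusion of $SO(n-r)$ is not a reduction.
\item[(B)] (\cite[Theorem 1.6]{BHJM}.) Let $n\equiv1\pmod4$, $n\ge5$, and let the inclusion of a closed connected subgroup $H\subset SO(n)$ be a reduction. Then, up to conjugation, either $H=SO(n)$, or $H\subset SO(n-1)$ is transitive on $S^{n-2}$, or $n=133$ and $H$ lies in the adjoint group of $E_7$.
\item[(C)] (\cite[Theorem 2.1]{CC}.) Let $n\ge8$, $n\ne15$. Let $H$ be $SO(m)$ with $m\ge4$, or $SU(m)$ or $Sp(m)$ with $m\ge2$, and let $\dim H<\dim SO(n)$. Then every reduction $H\to SO(n)$ is conjugate to the standard inclusion. Moreover, if $n=2l-1$ and the standard inclusion of $SU(l-3)$ is a reduction, then $8$ divides~$l$.
\end{enumerate}
The next lemma is a variant of \cite[Proposition 3.1]{CC}.

\begin{lemma}\label{l:orbit}
Let $\sigma\co H\to SO(n)$ be a reduction. If a closed subgroup $H'\subset H$ fixes $r$ orthonormal vectors, where $r<n$, then $\dim H/H'\ge n-r$.
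\end{lemma}

\begin{proof}
After a conjugation, the composition $H\to SO(n)\to SO(n)/SO(n-r)$ factors through $H/H'$. The target is $(n-r-1)$-connected. So if $\dim H/H'<n-r$, the composition is null-homotopic. Then $\tau$ comes from $SO(n-r)$, contrary to (A).
\end{proof}

\begin{lemma}\label{l:exceptional}
None of the following representations, extended trivially to $\R^n$, is a reduction:
\begin{enumerate}
\item the adjoint representations of $F_4$ for $n=55$, of $E_6$ for $n=79$, of $E_7$ for $n=133$ or $135$, and of $E_8$ for $n=255$;
\item the representation of $E_6$ on $\C^{27}$ for $n=55$ or $63$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Put $e=\dim H-(n-r)$. In the five cases $e$ equals $5$, $8$, $2$, $6$ and $10$. Suppose that $H$ has commuting subgroups $H''$ and $H'$ with $\dim H''\ge e$ and $\dim H'>e$. Then $H'$ fixes a subspace of $\R^n$ of dimension at least $e+n-\dim H=r$, and $\dim H/H'<n-r$. So Lemma~\ref{l:orbit} rules out a reduction. Such pairs are given by the root subsystems $A_2+A_2\subset F_4$, $A_2+2A_2\subset E_6$, $A_2+A_5\subset E_7$ and $A_4+A_4\subset E_8$.

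(2) The subgroup $\Spin(9)\subset F_4\subset E_6$ has codimension 42 in $E_6$ and fixes a complex 2-plane in $\C^{27}$. For $n=63$ we have $r=12$, the fixed subspace in $\R^n$ has dimension 13, and $42<n-r$. Lemma \ref{l:orbit} applies again. Let $n=55$. Since $SU(27)/SU(25)$ is 50-connected, the argument of Lemma \ref{l:orbit} shows that the standard inclusion of $SU(25)$ would be a reduction. This contradicts (C) with $l=28$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:Z}]
For $n\equiv1\pmod 4$ the claim follows from (B) and Lemma \ref{l:exceptional}. Let $n\equiv3\pmod4$. Then $n\ge11$ and $r<n/2$. By Bott periodicity $\pi_{n-1}(SO(n+1))=0$, so $\tau$ generates $\pi_{n-1}(SO(n))$. Also $2\tau=0$ because $n$ is odd, and $\tau\ne0$ by (A).

The group $G^0$ is finitely covered by a product of a torus and simply connected simple groups. For a simple factor $H$ and an irreducible summand $U$ of its representation on $\R^n$, let $H$ act on $U$ as before and trivially on $U^\perp$. The action of the product of the simple factors is the pointwise product of these homomorphisms, so on $\pi_{n-1}$ it induces their sum. The torus contributes nothing to $\pi_{n-1}$. Since $\pi_{n-1}(SO(n))=\{0,\tau\}$, one of these homomorphisms is a reduction. Fix the corresponding $H$ and $U$. Lemma \ref{l:orbit} with $H'=H$ and with $H'=\{1\}$ gives
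\begin{equation}\label{e:dims}
 \dim U>n-r>n/2,\qquad \dim H\ge n-r>\tfrac12\dim U .
\end{equation}

Suppose that $H$ is not transitive on the unit sphere of $U$. If $\dim U=n-r+1$, then the stabilizer of a unit vector of $U$ contradicts Lemma \ref{l:orbit}. Hence
\begin{equation}\label{e:range}
 n-r+2\le\dim U\le n .
\end{equation}
By (C), either $H$ is exceptional, or $H=\Spin(m)$ with $m\ge7$ and $U$ does not descend to $SO(m)$. By the Weyl dimension formula, the real irreducible representations of these kinds with $\dim U<2\dim H$ are the basic spin and half-spin representations and those of the following dimensions:
$$
 G_2\co 7,\,14,\,27;\qquad F_4\co 26,\,52;\qquad E_6\co 54,\,78;\qquad E_7\co 112,\,133;\qquad E_8\co 248 .
$$
In the spin case $\dim U$ is a power of 2. By \eqref{e:range}, $n+1=\dim U+M$ with $0<M<r<\dim U$. Then $r=r(M)\le M$, a contradiction. For $G_2$, \eqref{e:dims} forces $n=11$, and then \eqref{e:range} fails. For the other groups, the solutions $(\dim U,n)$ of \eqref{e:range} with $n\equiv3\pmod4$ are
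$$
 (26,27),\ (26,31),\ (52,55),\ (54,55),\ (54,63),\ (78,79),\ (133,135),\ (248,255).
$$
The first two are excluded by assumption and the others by Lemma \ref{l:exceptional}.

So $H$ is transitive on the sphere of $U$. It remains to check that its original action on $U^\perp$ is trivial. A simple group transitive on a sphere acts as the standard $SO(m)$, $SU(m)$ or $Sp(m)$, or as $G_2$, $\Spin(7)$ or $\Spin(9)$ on $\R^7$, $\R^8$ or $\R^{16}$ respectively (see \cite[7.13]{Besse}). By \eqref{e:dims}, $\dim U\ge8$. If $\dim U=8$, then $n=11$ and $\dim SO(U^\perp)=3<\dim H$. For $\Spin(9)$ on $\R^{16}$ we have $n\le23$, so $\dim U^\perp\le7<9$. In all other cases $U$ has the least dimension among the nontrivial real representations of $H$, and $\dim U^\perp<\dim U$. Thus $H$ fixes $U^\perp$, and we take $Z=U$.
\end{proof}

\section{Proof of Proposition \ref{prop:round}}\label{sec:round}

Choose $Z$ of the largest dimension $k$ such that $O(Z)\subset G$. By Proposition \ref{prop:Z}, $k>n/2$, and so $k\ge3$. We assume that $k<n$ and derive a contradiction. Write $\xi=(t,z)\in Z^\perp\oplus Z$. Then
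$$
 P(t,z)=\Phi(t,s),\qquad s=\tfrac12|z|^2,
$$
for a polynomial $\Phi$. As $P$ is even and is also even in $z$, it is even in $t$. Let $\iota(t,z)=(t,-z)$.

\begin{lemma}\label{l:split}
Every $L\in\g$ preserves $Z$ and $Z^\perp$.
\end{lemma}

\begin{proof}
The off-diagonal parts $\frac12(L-\iota L\iota)$ belong to $\g$. They form an $O(Z)$-invariant subspace of $Z^\perp\otimes Z$, which must be $Y\otimes Z$ for a subspace $Y\subset Z^\perp$. If $0\ne v\in Y$, then $G\supset O(Z\oplus\R v)$, contrary to the choice of~$Z$.
\end{proof}

Let $A$ be a Lipschitz local section of $\F$. Apply Lemma \ref{l:tangent} with $h=\ip\xi y^{d-1}$. In view of \eqref{e:LP}, almost everywhere we have
\begin{equation}\label{e:codazzi}
 \pd_{\la_b}(R_a\cdot P)=\pd_{\la_a}(R_b\cdot P)\qquad\text{for all }a,b\in T_uS^n,
\end{equation}
where the derivatives are taken in the variable $\xi$. We extract two consequences from this system.

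\subsection{Smoothness of the frames}

\begin{lemma}\label{l:smooth}
The bundle $\F$ has $C^\infty$ local sections.
\end{lemma}

\begin{proof}
First we show that an identity
\begin{equation}\label{e:power}
 dP_\xi(S\xi)=c\ip{y_0}\xi^d,
\end{equation}
with an operator $S$ and a vector $y_0\ne0$, forces $c=0$. Suppose that $c\ne0$. At $t=0$ the gradient of $P$ is a positive multiple of $|z|^{d-2}z$. So the left-hand side is divisible by $|z|^2$ there, which implies that $y_0\in Z^\perp$. Averaging over $O(Z)$, we may now assume that $S(t,z)=(S't,\kappa z)$. Setting $t=0$ gives $\kappa=0$.

The coefficient of $s^{d/2-1}$ in $\Phi$ is a quadratic form $\phi(t)$. It is positive definite, being a positive multiple of $\int_K\ip ty^2\ip ey^{d-2}dy$ for a unit vector $e\in Z$. The right-hand side of \eqref{e:power} does not contain $s$, and $d\ge4$, hence $d\phi_t(S't)=0$. So the flow of $S'$ preserves the ellipsoid $\{\phi\le1\}\subset Z^\perp$ and the Lebesgue measure. Therefore the left-hand side of \eqref{e:power} has zero integral over this ellipsoid. The right-hand side does not, a contradiction.

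Now take $A=A_0g$ from Lemma \ref{l:local}. Both $\la_a$ and $R_a-g^{-1}\pd_ag$ are smooth functions of $(u,g)$. In local coordinates on $S^n$ and $\Sigma$, the system \eqref{e:codazzi} thus takes the form
$$
 \sum_aC_a(u,g)\,\pd_ag=C_0(u,g)
$$
with smooth coefficients. We claim that its symbol $\sum\zeta_aC_a$ at $(u_0,\mathrm{id})$ is injective for all $\zeta\ne0$. Write $\zeta(a)=\la_a(y_0)$. If $L\in T_{\mathrm{id}}\Sigma$ lies in the kernel, then
$$
 \la_a(y_0)\,\pd_{\la_b}(L\cdot P)=\la_b(y_0)\,\pd_{\la_a}(L\cdot P)
$$
for all $a,b$. So $L\cdot P$ is constant along $y_0^\perp$ and equals $c\ip{y_0}\xi^d$. By the above $c=0$. Thus $L\in\g\cap T_{\mathrm{id}}\Sigma=\{0\}$, as claimed.

Consequently, near $u_0$ the Lipschitz map $g$ is a weak solution of the system
$$
 \sum_{a,b}\pd_b\big(C_b^TC_a\,\pd_ag\big)=\sum_b\pd_b\big(C_b^TC_0\big),
$$
which satisfies the Legendre--Hadamard condition. By the interior Schauder theory for such systems \cite[Chapter 5]{GM}, if the coefficients $C_a(u,g(u))$ and $C_0(u,g(u))$ are of class $C^{j,1/2}$, then $g\in C^{j+1,1/2}$. Induction from $j=0$ gives $g\in C^\infty$.
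\end{proof}

\subsection{An algebraic constraint}
Define a bilinear map $(\eta,\xi)\mapsto S_\eta\xi$ by $S_{\la_a}=\widehat R_a$, see \eqref{e:LP}. Then \eqref{e:codazzi} says that the 1-form
$$
 \alpha_\xi(\eta)=dP_\xi(S_\eta\xi)
$$
on $\R^n$ is closed.

\begin{lemma}\label{l:umbilic}
If $\alpha$ is closed, there is $v\in Z^\perp$ such that for all $z',z\in Z$ the $Z^\perp$-component of $S_{z'}z$ equals $\ip{z'}z\,v$.
\end{lemma}

\begin{proof}
The maps $S$ with closed $\alpha$ form a linear space on which $O(Z)$ acts. Replace $S$ by its average over $\{\mathrm{id},\iota\}$ minus its average over $O(Z)$. This replaces the component in question by its traceless part, and we must show that it is zero. We now have
$$
 S_{(t',z')}(t,z)=\big(\mu(z',z),\ \beta(t)z'+\delta(t')z\big),
$$
where the $Z^\perp$-valued bilinear form $\mu$ and the operators $\beta(t)$ and $\delta(t')$ are traceless. For each $(t,s)$, define a traceless bilinear form on $Z$ by
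$$
 M(z',z'')=\ip{\Phi_t}{\mu(z',z'')}+\Phi_s\ip{z''}{\beta(t)z'},
$$
where $\Phi_t$ is the gradient in $t$. Then
$$
 \alpha=M(dz,z)+\Phi_s\sum_i\ip z{\delta_iz}\,dt_i ,
$$
where $\delta(t')=\sum t'_i\delta_i$.

Restrict $\alpha$ to a sphere on which $t$ and $s$ are constant. Closedness means that $M$ is symmetric on every tangent space of this sphere. As $k\ge3$, $M$ is symmetric. Hence
$$
 2\alpha-d\big(M(z,z)\big)=-(\pd_sM)(z,z)\,ds+\sum_i\Big(2\Phi_s\ip z{\delta_iz}-(\pd_{t_i}M)(z,z)\Big)\,dt_i .
$$
This 1-form is closed and vanishes on the spheres, so it is the differential of a function of $(t,s)$. Its coefficients are therefore constant on each sphere. On each sphere they are also restrictions of traceless quadratic forms, so they vanish.

Thus $M$ does not depend on $s$, and $2\Phi_s\ip z{\delta_iz}=(\pd_{t_i}M)(z,z)$. Here the right-hand side is quadratic in $z$, while $\Phi_s$ has degree $d-2>0$ in $z$. So both sides vanish and $M$ is constant. It is zero at $t=0$, hence $M\equiv0$.

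Fix $z',z''\in Z$ and a unit vector $e\in Z$, and consider the operator
$$
 L(t,z)=\big(\ip ze\,\mu(z',z''),\ \ip{z''}{\beta(t)z'}\,e\big).
$$
We have $dP_\xi(L\xi)=\ip ze\,M(z',z'')=0$, so $L\in\g$. Lemma \ref{l:split} gives $\mu(z',z'')=0$.
\end{proof}

\subsection{A foliation by spheres}
For $u\in S^n$ and $A\in\F_u$, let $\D_u$ be the orthogonal complement of $A(Z^\perp)$ in $T_uS^n$. By \eqref{e:lambda}, $\D_u=\{a:\la_a\in Z\}$. For $a,b\in\D_u$ put $\gamma(a,b)=\ip{\la_a}{\la_b}$. By Lemma~\ref{l:split}, these objects do not depend on the choice of $A$. By Lemma \ref{l:smooth}, $\D$ is a smooth $k$-dimensional distribution and $\gamma$ is a smooth positive definite form on it.

Let $A$ be a smooth local section, so that \eqref{e:codazzi} holds everywhere. The fields $At$, $t\in Z^\perp$, span the normal bundle of $\D$. For $a,b\in\D_u$, formulas \eqref{e:R} and \eqref{e:lambda} and Lemma \ref{l:umbilic} give
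$$
 \ip{\pd_a(At)}b=-\la_b(R_at)=-\ip{S_{\la_a}\la_b}t=-\gamma(a,b)\ip vt .
$$
So for sections $a,b$ of $\D$, the normal component of the spherical covariant derivative $\nabla_ab$ equals $\gamma(a,b)\nu$, where $\nu$ is a smooth field normal to $\D$. This expression is symmetric in $a$ and $b$. Hence $\D$ is integrable, and its leaves have second fundamental form $\gamma\otimes\nu$.

We claim that every leaf $\Lambda$ is diffeomorphic to $S^k$. It is complete, and by the Gauss equation its sectional curvatures are at least 1. So it is compact by Myers' theorem. For $a$ tangent to $\Lambda$, choose a tangent vector $b\ne0$ with $\gamma(a,b)=0$. The Codazzi equation gives
$$
 \gamma(b,b)\,\nabla^\perp_a\nu=\big((\nabla_b\gamma)(a,b)-(\nabla_a\gamma)(b,b)\big)\,\nu .
$$
Thus along any curve in $\Lambda$ the field $\nu$ is a positive multiple of a parallel normal field. If $\nu$ vanishes at one point of $\Lambda$, it vanishes on $\Lambda$, and $\Lambda$ is a great sphere. Otherwise $\nu/|\nu|$ is parallel, and the subspace $\R u\oplus\D_u\oplus\R\nu\subset\R^{n+1}$ is the same for all $u\in\Lambda$. Then $\Lambda$ is a compact connected orientable hypersurface of a great $(k+1)$-sphere with sectional curvatures at least 1. By the theorem of do Carmo and Warner \cite{dCW}, such a hypersurface is diffeomorphic to $S^k$. This proves the claim.

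All leaves are compact and simply connected. By Reeb's local stability theorem they are the fibers of a bundle $S^n\to Y$ over a closed manifold of dimension $n-k<k$. The Gysin sequence with coefficients in $\mathbb Z/2$ contains the exact segment
$$
 H^k(S^n)\to H^0(Y)\to H^{k+1}(Y).
$$
The outer groups vanish because $\dim Y<k<n$, while the middle one does not. This contradiction shows that $k=n$, that is, $G=O(n)$.
\qed

\medskip
All three propositions of Section \ref{sec:plan} are now established, and with them Theorem \ref{t:main} and Corollary~\ref{c:nonsym}.

\end{document}
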